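\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\F{\mathcal{F}}
\def\S{\mathcal{S}}
\def\U{\mathcal{U}}
\def\Tr{\mathcal{T}}
\def\e{\varepsilon}
\def\f{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\len}{length}

\title{Exponential Acceleration of Geodesics on Generic Fluctuating Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed surface in $\R^3$ has arbitrarily small time-periodic fluctuations on which some geodesics gain speed exponentially fast. In positive genus this holds for an open and dense set of all fluctuations, of any amplitude. On a manifold of any dimension with non-elementary hyperbolic fundamental group, the exponent is at least the Thurston length of the loop of metrics, with equality in negative curvature.
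\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension at least $2$, and let $g=(g_t)_{t\in\T}$ be a smooth loop of Riemannian metrics on $M$, where $\T=\R/2\pi\mathbb{Z}$. A \emph{geodesic} of $g$ is an extremal of $\int\frac12|\dot q|_t^2\,dt$, or equivalently the projection of an orbit of the Hamiltonian $\frac12|p|_t^2$ on $T^*M$. Its speed $v(t)=|\dot q(t)|_t$ satisfies
\begin{equation}\label{eq_speed}
\frac{d}{dt}\log v=f_t(\dot q/v),\qquad f_t(u)=-\tfrac12(\partial_tg_t)(u,u).
\end{equation}
Hence geodesics exist for all time, and their speed grows at most exponentially. We call a geodesic \emph{exponentially diffusive} if $\liminf_{t\to\infty}t^{-1}\log v(t)>0$, and \emph{oscillatory} if $\liminf_{t\to\infty}v(t)<\infty=\limsup_{t\to\infty}v(t)$. The loop $g$ is \emph{accelerating} if it has geodesics of both kinds. Not every loop is accelerating: all speeds are bounded if $g_t=c(t)g_0$, or if the $g_t$ are translation-invariant metrics on a torus.

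Suppose now that $M$ is a closed surface in $\R^3$. A \emph{fluctuation} of $M$ is a smooth map $G:\T\times M\to\R^3$ such that every $G_t$ is an embedding. It defines a loop of metrics by pulling back the Euclidean metric. We give the space $\F$ of fluctuations the $C^\infty$ topology on $\T\times M$, and regard static embeddings as constant fluctuations.

\begin{question}\label{question_main}
Is a generic fluctuation, or a generic loop of metrics, accelerating?
\end{question}

Clarke \cite{Cl24} considered surfaces that have a hyperbolic closed geodesic with a transverse homoclinic. For these he constructed particular small fluctuations with oscillatory geodesics and geodesics whose speed tends to infinity. He left open whether such behaviour occurs for generic small fluctuations of generic surfaces. Our main result shows that it does, at the fastest possible (exponential) order of growth, and that in positive genus smallness is irrelevant.

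\begin{theorem}\label{theorem_main}
Let $M$ be any closed connected surface in $\R^3$.
\begin{enumerate}[(i)]
\item If $M$ is not a sphere, the accelerating fluctuations contain an open and dense subset of the whole space $\F$.
\item If $M$ is a sphere, there is an open set $\U\subset\F$, containing an open and dense set of static embeddings, such that the accelerating fluctuations contain an open and dense subset of $\U$.
\end{enumerate}
In particular, every closed surface in $\R^3$ has arbitrarily $C^\infty$-small accelerating fluctuations. The same statements hold for loops of metrics on closed orientable surfaces.
\end{theorem}

In genus at least $2$ the generic condition is explicit, and it extends to higher dimensions. Let $d_t$ be the distance defined by $g_t$ on the universal cover $X$ of $M$. For $a\in\pi_1(M)$ let $\ell_t(a)=\lim_{k\to\infty}d_t(x,a^kx)/k$ be the stable length of $a$. When $\pi_1(M)$ is word-hyperbolic and non-elementary, set
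\begin{equation}\label{eq_thurston}
\Theta(g)=\sup\sum_{j=1}^k\log\frac{\ell_{t_j}(a_j)}{\ell_{t_{j+1}}(a_j)},
\end{equation}
where the supremum is over all $k\ge1$, all times $t_1<\dots<t_{k+1}=t_1+2\pi$, and all elements $a_j$ of infinite order. For a loop of hyperbolic surfaces, $\Theta(g)$ is the length of the reversed loop in Thurston's asymmetric metric \cite{Th}. Clearly $\Theta(g)\ge0$, with equality if and only if every ratio $\ell_t(a)/\ell_t(b)$ is independent of $t$. Define the acceleration exponent per period by
\[
\lambda(g)=\sup\,\liminf_{t\to\infty}\frac{2\pi}{t}\log v(t),
\]
the supremum being over nonconstant geodesics.

\begin{theorem}\label{theorem_rate}
Let $M$ have any dimension, and suppose $\pi_1(M)$ is word-hyperbolic and non-elementary. Then every loop of metrics satisfies $\lambda(g)\ge\Theta(g)$, and $g$ is accelerating if $\Theta(g)>0$. If every $g_t$ has negative sectional curvature, then $\lambda(g)=\Theta(g)$.
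\end{theorem}

By marked length spectrum rigidity \cite{Cr,Ot}, it follows that a loop of negatively curved metrics on a surface is accelerating unless all the $g_t$ are homothetic through diffeomorphisms isotopic to the identity. In the latter case $\lambda(g)=0$.

For the sphere we use the following statement, which is also valid in every dimension.

\begin{theorem}\label{theorem_horseshoe}
Suppose a metric $g^0$ on $M$ has a hyperbolic closed geodesic with a transverse homoclinic. Then there are hyperbolic closed geodesics $\gamma_1,\gamma_2$ with different images, a neighbourhood $\U$ of the constant loop $g^0$, and $C>0$ with the following property. For $g\in\U$, let $L_i(t)$ be the length of the continuation of $\gamma_i$ to $g_t$, and put
\[
\Delta=\int_0^{2\pi}\Big|\frac{d}{dt}\log\frac{L_1}{L_2}\Big|\,dt,\qquad \mu=\|\partial_tg\|_{C^1(\T\times M)}.
\]
If $\Delta>0$, then for every $v_0\ge C(\mu/\Delta)^2$ there are an exponentially diffusive geodesic and an oscillatory geodesic with $v(0)=v_0$.
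\end{theorem}

For $G_t=G^0+\e\cos t\,V$, with $V$ as in Lemma \ref{lemma_separation} below, $\mu/\Delta$ stays bounded as $\e\to0$. We therefore recover the theorem of \cite{Cl24}, including its assertion that the initial speed is of order $1$.

The proofs of Theorem \ref{theorem_main}(i) and of the lower bound in Theorem \ref{theorem_rate} are variational. We minimise the action $\int(\frac12|\dot q|_t^2-\alpha(\dot q))\,dt$, where $\alpha$ is a large closed $1$-form on a covering of $M$. Minimisers are geodesics with speed comparable to $|\alpha|$, and they cross a whole period regardless of the bifurcations of the \emph{frozen} metrics $g_t$. At finitely many times in each period we change $\alpha$, but only away from the minimisers of the frozen problem. Homogeneity allows these changes to be comparable to $\alpha$ itself, and two of them suffice to multiply $\alpha$ by a factor larger than $1$. The frozen minimisers are located in Section \ref{section_frozen}. In Section \ref{section_perturbations} we show that the required conditions can be achieved by perturbing the embedding, and in Section \ref{section_chains} we construct the geodesics. The appendix states the known results that we use.

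Unbounded energy growth for geodesic flows perturbed by a time-dependent potential is Mather's acceleration problem; there the optimal growth is linear \cite{BT,DLS,GL}. For time-dependent metrics, the closest earlier work is that of Gelfreich and Turaev \cite{GT}. They obtain exponential growth, and formulas for the fastest rate, when a chaotic hyperbolic set of the frozen flows can be continued for all $t$ and satisfies a nondegeneracy condition. The mechanism of Theorem \ref{theorem_horseshoe} is theirs; we give a proof in order to obtain the speed threshold and the oscillatory geodesics. Theorem \ref{theorem_main}(ii) combines it with generic homoclinics from \cite{Cl22,CO}, and the formula for $\lambda$ in negative curvature is of the same type as theirs. The essentially new statements are Theorem \ref{theorem_main}(i) and the lower bound in Theorem \ref{theorem_rate}, where no hyperbolic set is assumed to persist, or even to exist. The idea of changing a closed form away from the minimisers is due to Mather \cite{Ma}; see also Bernard \cite{Be}. Lemma \ref{lemma_generic} adapts a convexity argument of Ma\~n\'e \cite{Mn}.

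We do not answer Question \ref{question_main} completely. Two cases remain open.
\begin{itemize}
\item \textbf{Large Fluctuations of the Sphere:} The sphere carries no nontrivial closed $1$-forms, and we have no other way of following an orbit through a period during which horseshoes appear and disappear.
\item \textbf{Genericity in Higher Dimensions:} Theorems \ref{theorem_rate} and \ref{theorem_horseshoe} apply in all dimensions, but we prove that their hypotheses are $C^\infty$-dense only for surfaces.
\end{itemize}

\section{Analysis of the Frozen Problem}\label{section_frozen}

Throughout the paper, $C$ denotes positive constants that may change from line to line.

\subsection{Frozen Minimisers and Gates}

A \emph{setting} for the loop $g$ consists of:
\begin{itemize}
\item a connected covering $N\to M$, to which we lift the metrics;
\item a finite-dimensional normed space $E\ne0$ of bounded smooth closed $1$-forms on $N$, in which only $0$ is exact;
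\item nonempty compact sets $K_0\subset K\subset N$ such that any curve with endpoints in $K_0$, defined on any compact time interval and minimising $\int\frac12|\dot q|_t^2\,dt$ in its homotopy class, lies in $K$.
\end{itemize}
Fix $t$ and $\alpha^\pm\in E$. For $a<0<b$, the \emph{defect} of a curve $y:[a,b]\to N$ is
\begin{equation}\label{eq_defect}
\D(y)=\int_a^b\Big(\tfrac12|y'|_t^2+\tfrac12-\alpha(y')\Big)d\tau=\int_a^b\tfrac12\big(|y'|_t-1\big)^2d\tau+\len_t(y)-\int_y\alpha,
\end{equation}
where $\alpha$ stands for $\alpha^-$ when $\tau<0$ and for $\alpha^+$ when $\tau>0$.

\begin{definition}
A \emph{frozen minimiser} for $(t,\alpha^-,\alpha^+)$ is a Lipschitz curve $y:\R\to K$ with $y(0)\in K_0$ that minimises $\D$, on every interval $[a,b]$ with $a<0<b$, among the $W^{1,2}$ curves in $N$ that have the same endpoints and lie in $K_0$ at $\tau=0$. An open subset $U$ of $N$ contained in $K_0$ is a \emph{gate} for $(t,\alpha^-,\alpha^+)$ if $\alpha^-=\alpha^+$ on $U$ and every frozen minimiser has $y(0)\in U$.
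\end{definition}

Multiplying $\alpha^\pm$ by the same positive number only rescales the parameter of the frozen minimisers, so it preserves gates. We say that $\alpha\in E$ is \emph{normalised} at time $t$ if $\int_\sigma\alpha\le\len_t(\sigma)$ for all closed curves $\sigma$ in $N$, and if for some $L>0$ there are loops $\sigma_k$ with a common base point such that $\int_{\sigma_k}\alpha=kL$ and $\len_t(\sigma_k)=kL+O(1)$.

\begin{lemma}\label{lemma_unit}
Let $\alpha^\pm$ be normalised and let $y$ be a frozen minimiser. Then each half of $y$ lifts to a minimising $g_t$-geodesic ray of unit speed in $X$, and the defects of $y|_{[-T,0]}$ and $y|_{[0,T]}$ are bounded uniformly in $T$.
\end{lemma}

\begin{proof}
Since $\alpha^+$ is closed, $y|_{[0,T]}$ minimises energy in its homotopy class. So it lifts to a minimising geodesic, of some constant speed $u$. Closing it up by an arc of bounded length shows that its defect is at least $\frac12(u-1)^2T-O(1)$. Now join $y(0)$ to the base point of $\sigma_k$, where $k=\lfloor T/L\rfloor$, follow $\sigma_k$, and go on to $y(T)$. Parametrised with constant speed on $[0,T]$, this curve has defect $O(1)$. Both claims follow, and the other half is treated in the same way.
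\end{proof}

\subsection{Hyperbolic Fundamental Groups}\label{section_hyperbolic}

Let $\Gamma=\pi_1(M)$ be hyperbolic and non-elementary, let $o\in X$, and let $a_1,\dots,a_m\in\Gamma$ have infinite order. Replacing $a_i$ by a conjugate of a positive power does not change the ratios $\ell_s(a_i)/\ell_t(a_i)$. By (A3) of the appendix we may therefore assume that there are $w_1,\dots,w_m\in\Gamma$ such that the $a_i$ and $w_i$ freely generate a quasi-isometrically embedded subgroup $F$. We identify the vertices of its Cayley tree $\Tr$ with the points of $Fo\subset X$.

For a large integer $n$, put
\[
H=\langle w_1^na_1w_1^{-n},\dots,w_m^na_mw_m^{-n}\rangle,\qquad N=X/H.
\]
Let $\Tr_n\subset\Tr$ be the subtree formed by the $H$-translates of the segments $[1,w_i^n]$ and of the lines $\{w_i^na_i^j\}_{j\in\mathbb{Z}}$. The graph $\Tr_n/H$ is a star with $m$ legs of $n$ edges each, with one $a_i$-edge attached as a loop at the tip $e_i$ of the $i$th leg. Let $\pi$ send each point of $X$ to a $d_0$-nearest vertex of $\Tr_n$, chosen $H$-equivariantly.

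In this subsection the constants $C$ depend on $g$ and $F$, but not on $t$, on $n$, or on the number $R$ introduced below. The metrics $d_t$ are uniformly equivalent and $\Tr_n$ is a subtree of $\Tr$, so (A1) and (A2) give the following.
\begin{enumerate}[(H1)]
\item A $d_t$-geodesic between vertices $x,z$ of $\Tr$ is within Hausdorff distance $C$ of the vertices of the segment $[x,z]$. Hence $d_t(x,z)\ge d_t(x,x')+d_t(x',z)-C$ for each vertex $x'$ of $[x,z]$.
\item If $b$ is one of the generators of $F$, then $|j|\,\ell_t(b)\le d_t(o,b^jo)\le|j|\,\ell_t(b)+C$. The first inequality is subadditivity, and the second follows from (H1).
\item We have $d_0(\pi x,\pi x')\le C(1+d_0(x,x'))$. If $d_0(\pi x,\pi x')\ge C$, every $d_t$-geodesic from $x$ to $x'$ passes within distance $C$ of each vertex of $[\pi x,\pi x']$.
\end{enumerate}

For a vertex $x$ of $\Tr_n$, let $\theta_i(x)$ be the signed number of $a_i$-edges in $[1,x]$. Choose a smooth compactly supported $\beta\ge0$ on $X$ with $\sum_{\gamma\in\Gamma}\beta\circ\gamma^{-1}=1$, and define
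\[
\f_i=\sum_{\gamma\in\Gamma}\theta_i\big(\pi(\gamma o)\big)\,\beta\circ\gamma^{-1}.
\]
Then $\f_i\circ h=\f_i+\theta_i(h)$ for $h\in H$, so $d\f_i$ descends to a closed form $\omega_i$ on $N$. The forms $\omega_i$ are dual to the generators of $H$. By (H3) we have $|\f_i-\theta_i\circ\pi|\le C$ and $|d\f_i|\le C$, and $d\f_i$ vanishes near $x$ unless $\pi x$ is within $C$ edges of an $a_i$-edge of $\Tr_n$.

Let $E$ be the span of the $\omega_i$, and let $K_0$ be the image in $N$ of $\{x:d_0(x,\pi x)\le R\}$. Suppose a curve minimises $\int\frac12|\dot q|_t^2\,dt$ in its homotopy class. By the Cauchy--Schwarz inequality, each subarc of its lift has length at most $C$ times the distance between its ends. If its endpoints lie in $K_0$, then (A1) and (H1) confine it to a fixed compact set $K$. Thus we have a setting.

For $c\in[0,\infty)^m\setminus\{0\}$ write $\omega_c=\sum c_i\omega_i$. We call an index $i$ \emph{leading} for $(t,c)$ if it maximises $c_i/\ell_t(a_i)$.

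\begin{lemma}\label{lemma_hyperbolicgates}
The following holds if $n$ and $R$ are large enough. Let $t\in\T$, $J\subset\{1,\dots,m\}$ and $c^\pm\in[0,\infty)^m\setminus\{0\}$. Suppose that $c_i^-=c_i^+$ for $i\notin J$, and that no index of $J$ is leading for $(t,c^-)$ or $(t,c^+)$. Then
\[
U_J=\operatorname{int}K_0\setminus\bigcup_{i\in J}\supp\omega_i
\]
is a gate for $(t,\omega_{c^-},\omega_{c^+})$.
\end{lemma}

\begin{proof}
The two vectors have the same leading indices, and we may assume that $\max_ic_i^\pm/\ell_t(a_i)=1$. Let $Y$ be the star obtained from $\Tr_n/H$ by collapsing the loops, and let $p:\Tr_n\to Y$ be the projection. Give each $w_i$-edge the length $\ell_t(w_i)$, and denote the resulting metric on $Y$ by $d_Y$. Put $\ell_*=\min_{i,t}\ell_t(w_i)>0$.

\emph{Step 1: a lower bound.} Let $c$ be $c^-$ or $c^+$, let $\f=\sum c_i\f_i$, and put $\Phi(x,z)=d_t(x,z)-\f(z)+\f(x)$. Let $x,z$ be vertices of $\Tr_n$. Suppose that $[x,z]$ contains $A_i$ edges labelled $a_i$, that the $a$-edges form $r$ maximal runs, and that the $w$-edges have total length $W$. The segment consists of at most $3r+2$ powers of single generators, so (H1) and (H2) give
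\[
\Phi(x,z)\ge W+\sum_i\big(\ell_t(a_i)-c_i\big)A_i-C(r+1).
\]
Each run of $a$-edges other than the first and the last is preceded and followed by a full leg. Deleting these return trips leaves a path from $px$ to $pz$ in $Y$. Hence $W\ge d_Y(px,pz)+2n\ell_*\max\{r-2,0\}$, and for large $n$ we obtain
\begin{equation}\label{eq_lower}
\Phi(x,z)\ge d_Y(px,pz)+r+\sum_i\big(\ell_t(a_i)-c_i\big)A_i-C.
\end{equation}
Applying this to $x=o$ and $z=h^ko$, with $h\in H$ and $k\to\infty$, shows that $\int_\sigma\omega_c\le\len_t(\sigma)$ for closed curves $\sigma$. By (H2), applied to a leading $a_i$, the form $\omega_c$ is normalised.

\emph{Step 2: the defect of a minimiser.} Let $y$ be a frozen minimiser. Lift it to $X$ and put $z_0=\pi y(0)$. Since $y$ stays over $K$, Lemma \ref{lemma_unit} shows that $\Phi(z_0,\pi y(T))$ is bounded as $T\to\infty$; this bound may depend on $n$ and $R$. By \eqref{eq_lower}, the segments $[z_0,\pi y(T)]$ contain boundedly many $w$-edges and boundedly many nonleading $a$-edges. Their lengths tend to infinity, so they contain vertices lying over leading tips and arbitrarily far from $z_0$.

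By (H3), there is an arbitrarily large $b$ such that $y(b)$ is within distance $C$ of a vertex $z_+$ over a leading tip $e_+$, and such that $y|_{[0,b]}$ passes within distance $C$ of $z_0$. Therefore
\[
\D(y|_{[0,b]})\ge d_t(y(0),z_0)+\Phi(z_0,z_+)-C\ge d_t(y(0),z_0)+d_Y(pz_0,e_+)-C.
\]
The same argument in negative time gives $a<0$, a vertex $z_-$ and a leading tip $e_-$. Adding the two estimates,
\begin{equation}\label{eq_defectlower}
\D(y|_{[a,b]})\ge2d_t(y(0),z_0)+d_Y(e_-,pz_0)+d_Y(pz_0,e_+)-C.
\end{equation}

\emph{Step 3: a competitor.} In $N$, join $y(a)$ to the tip $e_-$ by a short arc, go $j$ times in the positive direction round the loop there, follow the segment $[e_-,e_+]$ of the star, and join $e_+$ to $y(b)$ by a short arc. Realise each of the at most three powers of generators involved by a minimising $g_t$-geodesic in its homotopy class. As $b-a$ is large, we can choose $j\ge0$ so that the total length differs from $b-a$ by at most $C$. Parametrise the curve with constant speed on $[a,b]$.

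By (H1), this curve lies in $K_0$ if $R$ is large, and it misses $\supp\omega_i$ for $i\in J$ if $n$ is large. So it is an admissible competitor, and $\omega_{c^-}=\omega_{c^+}$ along it. By (H2) and \eqref{eq_defect}, its defect is at most $d_Y(e_-,e_+)+C$. Comparing with \eqref{eq_defectlower} gives
\[
2d_t(y(0),z_0)+\big(d_Y(e_-,pz_0)+d_Y(pz_0,e_+)-d_Y(e_-,e_+)\big)\le C.
\]
Both terms on the left are nonnegative. The bound on the first shows that $y(0)\in\operatorname{int}K_0$ if $R$ is large. The bound on the second shows that $pz_0$ is within distance $C$ of $[e_-,e_+]$, and hence at distance at least $n\ell_*-C$ from each tip $e_i$ with $i\in J$. For large $n$ this gives $y(0)\notin\supp\omega_i$.
\end{proof}

\subsection{The Torus}

Let $M$ be a $2$-torus, and take $N=K=K_0=M$. Denote by $\|\cdot\|_t$ the stable norm of $g_t$ on $H_1(M;\R)$, and by $\|\cdot\|_t^*$ its dual. For a primitive integral class $h$, define the convex cone
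\[
\mathcal{C}_t(h)=\{c\in H^1(M;\R):c(h)=\|c\|_t^*\,\|h\|_t\}.
\]
It has nonempty interior exactly when $\|\cdot\|_t$ is not differentiable at $h$.

\begin{lemma}\label{lemma_torusminimisers}
Suppose $h$ contains a unique shortest closed $g_t$-geodesic $\gamma$. If the class $c$ of a closed form $\omega$ lies in the interior of $\mathcal{C}_t(h)$, then every frozen minimiser for $(t,\omega,\omega)$ has image $\gamma$.
\end{lemma}

\begin{proof}
We may assume that $\|c\|_t^*=1$. Then $\omega$ is normalised, with $\sigma_k$ the $k$th iterate of $\gamma$. Since $K_0=M$, a frozen minimiser $y$ is a minimal geodesic. By Lemma \ref{lemma_unit} it has unit speed and $\int_{y|_{[0,T]}}\omega=T+O(1)$. Its asymptotic direction $\xi$ therefore satisfies $c(\xi)=\|\xi\|_t$, and by strict convexity (B2), $\xi$ is the direction of $h$.

Suppose $y$ is not $\gamma$. By (B3), its lift joins two adjacent lifts of $\gamma$. Choose $a_j\to-\infty$ and $b_j\to\infty$ such that $y(a_j)$ and $y(b_j)$ converge to the same point of $\gamma$. Consider competitors that consist of two short arcs and a whole number of turns round $\gamma$, with speed $1+O(1/(b_j-a_j))$. Their defects tend to $0$. Closing up $y|_{[a_j,b_j]}$ by a short arc thus gives closed curves $\sigma_j'$ with $\len_t(\sigma_j')-c(\sigma_j')\le o(1)$.

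These curves have the same intersection number $\pm1$ with $h$, so there is a class $c'$ with $c'(h)=0$ and $c'(\sigma_j')=1$. For small $\kappa>0$ we have $c+\kappa c'\in\mathcal{C}_t(h)$, and hence $\|c+\kappa c'\|_t^*=1$. It follows that $\len_t(\sigma_j')-c(\sigma_j')\ge\kappa$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma_torusgates}
Suppose that, for both $g_{t_1}$ and $g_{t_2}$, every primitive class contains a unique shortest closed geodesic, and that the two stable norms are not proportional. Then there are cohomologically independent closed forms $\eta_1,\eta_2$ and open sets $U_1,U_2$ such that $\eta_i=0$ on $U_i$, and $U_i$ is a gate for $(t_i,\omega,\omega)$, where $\omega=\eta_1+\eta_2$ and $E=\operatorname{span}(\eta_1,\eta_2)$.
\end{lemma}

\begin{proof}
By strict convexity, $\|\cdot\|_{t_i}^*$ is $C^1$ away from $0$. Let $\xi_i(c)$ be the direction in $H_1(M;\R)$ of its differential at $c$. If $\xi_1=\xi_2$ everywhere, then the logarithms of the two dual norms have the same differential by Euler's identity, and the norms are proportional. So $\xi_1\ne\xi_2$ on some open arc of rays in $H^1(M;\R)$. The two directions are never opposite, since $c$ is positive on both.

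Every open arc meets the interior of some cone $\mathcal{C}_{t_i}(h)$. Indeed, if $\xi_i$ is constant on the arc, then the stable norm is not differentiable in that direction, which is therefore rational by (B2). Otherwise $\xi_i$ takes a rational value $h$ on the arc, and the convex cone $\mathcal{C}_{t_i}(h)$ has nonempty interior by (B2) and the uniqueness hypothesis.

Applying this twice, we find independent primitive classes $h_1,h_2$ and a class $c$ in the interiors of both $\mathcal{C}_{t_1}(h_1)$ and $\mathcal{C}_{t_2}(h_2)$. Write $c=c_1+c_2$ with $c_i(h_i)=0$. Since $c$ is positive on $h_1$ and $h_2$, the $c_i$ are nonzero and independent. The shortest $g_{t_i}$-geodesic in the class $h_i$ is simple, so $c_i$ has a representative $\eta_i$ that vanishes on an annular neighbourhood $U_i$ of it. Now apply Lemma \ref{lemma_torusminimisers}.
\end{proof}

\section{Perturbations of the Surface}\label{section_perturbations}

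In this section $M$ is a closed orientable surface, and $\S$ is either the space of its embeddings in $\R^3$ or the space of its metrics. Let $\gamma$ be a closed geodesic of $G\in\S$, parametrised by arclength. The first variation of its length in the direction of a map $V:M\to\R^3$, or of a symmetric tensor $V$, is respectively
\[
\delta_\gamma(V)=-\int\big\langle(G\circ\gamma)'',V\circ\gamma\big\rangle\,ds\qquad\text{or}\qquad\delta_\gamma(V)=\frac12\int V(\gamma',\gamma')\,ds.
\]

\begin{lemma}\label{lemma_separation}
If the closed geodesics $\gamma_1,\gamma_2$ have different images, there is $V$ with $\delta_{\gamma_1}(V)\ne0=\delta_{\gamma_2}(V)$.
\end{lemma}

\begin{proof}
The two images have finitely many intersections and self-crossings. For embeddings, the acceleration of the closed space curve $G\circ\gamma_1$ is nonzero on an open set, and hence at some point $x$ that is neither a self-crossing nor on $\gamma_2$. Let $V$ be the acceleration vector at $x$ times a bump function supported near $x$. For metrics, multiply the metric by such a bump function.
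\end{proof}

For a nontrivial free homotopy class $a$, let $L_a(G)$ be the least length of a curve in $a$.

\begin{lemma}\label{lemma_generic}
Let $a,b$ be classes that are independent in real homology, and let $\kappa>0$. There is a dense set of $G\in\S$ such that $L_a(G)/L_b(G)\ne\kappa$, and such that in each nontrivial free homotopy class all shortest closed geodesics have the same image.
\end{lemma}

\begin{proof}
Fix $G\in\S$. Choose directions $V_1,V_2,\dots$ with $C^\infty$-dense span and $\|V_k\|_{C^k}\le2^{-k}$. For $s$ in a small ball of the Hilbert space $\ell^2$, put $G_s=G+\sum s_kV_k$. The map $s\mapsto G_s$ is continuous into $\S$.

Fix a nontrivial class $h$. The function $s\mapsto L_h(G_s)$ is the infimum of the lengths of a family of curves whose $G$-lengths are bounded. These lengths are smooth in $s$, with uniformly bounded first and second derivatives. So $L_h(G_s)-C_h|s|^2$ is continuous and concave for some $C_h$. By Mazur's theorem \cite{Ph}, such a function on a separable Banach space is G\^ateaux differentiable on a dense $G_\delta$ set. Let $\mathcal{R}$ be the intersection of these sets over all $h$.

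Let $s\in\mathcal{R}$, and let $\gamma$ be any shortest $G_s$-geodesic in $h$. As a function of the parameter, the length of the fixed curve $\gamma$ touches $L_h$ from above at $s$. Hence $\partial L_h/\partial s_k=\delta_\gamma(V_k)$ for all $k$. The functional $\delta_\gamma$ is therefore the same for all such $\gamma$, and by Lemma \ref{lemma_separation} they have the same image.

The shortest geodesics in $a$ and $b$ have different images, so the same lemma shows that $\log(L_a/L_b)$ has nonzero derivative at each point of $\mathcal{R}$. Thus $\{L_a/L_b\ne\kappa\}$ is open and dense in the ball, and its intersection with $\mathcal{R}$ is dense.
\end{proof}

\section{Construction of Transition Chains}\label{section_chains}

\subsection{Shadowing a Chain of Closed Forms}

Fix a setting and times $t_1<\dots<t_k<t_1+2\pi$, and extend the sequence by $t_{j+k}=t_j+2\pi$. For each residue $j$ modulo $k$, suppose we are given finitely many pairs $(\A,U)$, where $\A\subset(E\setminus\{0\})^2$ is compact and $U$ is a gate for $(t_j,\alpha^-,\alpha^+)$ whenever $(\alpha^-,\alpha^+)\in\A$.

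We call a sequence $(\alpha_j)_{j\ge0}$ in $E$ an \emph{$\e$-chain} if $|\alpha_j|\ge1/\e$ for all $j$, and if for each $j\ge1$ one of the pairs $(\A,U)$ given for the residue of $j$ has the following two properties: $\alpha_{j-1}=\alpha_j$ on $U$, and a positive multiple of $(\alpha_{j-1},\alpha_j)$ is within distance $\e$ of $\A$.

\begin{proposition}\label{prop_shadowing}
There are $\e,C>0$ such that, for every $\e$-chain, some geodesic of $g$ satisfies
\begin{equation}\label{eq_comparable}
C^{-1}|\alpha_j|\le v(t)\le C|\alpha_j|\qquad\text{for all }j\ge0\text{ and }t\in[t_j,t_{j+1}].
\end{equation}
If $N=K=K_0=M$, the same conclusion holds, with the same chains, for every loop in a neighbourhood of $g$.
\end{proposition}

\begin{proof}
Fix $x_*\in K_0$ and $P\ge1$, and minimise
\[
\sum_{j=0}^{P-1}\int_{t_j}^{t_{j+1}}\Big(\tfrac12|\dot q|_t^2-\alpha_j(\dot q)\Big)dt
\]
over the $W^{1,2}$ curves in $N$ with $q(t_0)=q(t_P)=x_*$ and $q(t_j)\in K_0$ for all $j$. A minimiser $q$ exists because $N$ is complete and the forms are bounded. On each $[t_j,t_{j+1}]$ it minimises the $j$th term with fixed endpoints. As $\alpha_j$ is closed, this piece is a geodesic, and it lies in $K$.

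\emph{Speed.} By \eqref{eq_speed}, the speed on $[t_j,t_{j+1}]$ is within a bounded factor of a single number $v_j$. So the $j$th term is at least $C^{-1}v_j^2-C|\alpha_j|v_j$. Since $E$ contains no nonzero exact form, there is a finite set of loops at $x_*$ such that every $\alpha\in E$ has integral at least $C^{-1}|\alpha|$ over one of them. Compare $q$ with a constant speed curve that goes from $q(t_j)$ to $x_*$, runs $\lfloor\kappa|\alpha_j|\rfloor$ times round the appropriate loop, and goes on to $q(t_{j+1})$. For a small fixed $\kappa>0$ and small $\e$, this curve has action at most $-C^{-1}|\alpha_j|^2$. The two bounds together give \eqref{eq_comparable} for $q$.

\emph{Passage through the gates.} We claim that if $\e$ is small, then for $0<j<P$ the point $q(t_j)$ lies in the set $U$ associated with the index $j$. Otherwise there is a sequence of counterexamples $q_\nu$ with $\e\to0$; for the last assertion of the proposition we also let the loops converge to $g$. Passing to a subsequence, we may assume that the residue of $j=j(\nu)$ and the pair $(\A,U)$ are fixed, and that
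\[
s_\nu^{-1}(\alpha_{j-1},\alpha_j)\to(\alpha^-,\alpha^+)\in\A\qquad\text{for some }s_\nu\to\infty.
\]
Restrict $q_\nu$ to $[t_{j-1},t_{j+1}]$ and put $y_\nu(\tau)=q_\nu(t_j+\tau/s_\nu)$. These curves lie in $K$, are uniformly Lipschitz by \eqref{eq_comparable}, and are defined on intervals that exhaust $\R$. A subsequence converges locally uniformly to a Lipschitz curve $y:\R\to K$ with $y(0)\in K_0\setminus U$.

Subject to the constraint at $\tau=0$, the curve $y_\nu$ minimises the action defined by the metrics at times $t_j+\tau/s_\nu$ and the forms $\alpha_{j-1}/s_\nu$ and $\alpha_j/s_\nu$. On compact intervals these data converge uniformly to $g_{t_j}$ and $\alpha^\pm$. The action is lower semicontinuous. Moreover, a competitor for $y$ on $[a,b]$ becomes a competitor for $y_\nu$ after a modification near $a$ and $b$ whose cost tends to $0$. Hence $y$ is a frozen minimiser for $(t_j,\alpha^-,\alpha^+)$, which contradicts the fact that $U$ is a gate.

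\emph{Conclusion.} The set $U$ is open, lies in $K_0$, and $\alpha_{j-1}=\alpha_j$ on it. Near the time $t_j$, the curve $q$ is therefore an unconstrained local minimiser of an action containing a single closed form. So $q$ is a smooth geodesic on all of $[t_0,t_P]$. Its initial condition lies in a compact set independent of $P$. Let $P\to\infty$ along a subsequence and project to $M$.
\end{proof}

\begin{lemma}\label{lemma_twogates}
Let $t_1<t_2<t_1+2\pi$, let $\eta_1,\eta_2\in E$, and suppose $\omega=\eta_1+\eta_2\ne0$. Suppose that $U_i$ is a gate for $(t_i,\omega,\omega)$ and that $\eta_i=0$ on $U_i$, for $i=1,2$. Then $g$ is accelerating. If $N=K=K_0=M$, so is every nearby loop.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop_shadowing} with $\A=\{(\omega,\omega)\}$. For a small fixed $\kappa>0$ and all large $s$, the transitions
\[
s\,\omega\ \xrightarrow{\ t_1\ }\ s\,(\omega\pm\kappa\eta_1)\ \xrightarrow{\ t_2\ }\ s\,(1\pm\kappa)\,\omega
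\]
are allowed in an $\e$-chain. So in each period we may multiply $s$ by either $1+\kappa$ or $1-\kappa$, provided that it stays large. Always choosing $1+\kappa$ gives an exponentially diffusive geodesic. Alternating longer and longer ascents with descents to a fixed large level gives an oscillatory one.
\end{proof}

\subsection{Fluctuations of Arbitrary Amplitude}

\begin{proof}[Proof of Theorem \ref{theorem_rate}]
\emph{The lower bound.} Fix times $t_j$ and elements $a_1,\dots,a_k$ as in \eqref{eq_thurston}, and let $\Sigma$ be the corresponding sum. Use the setting of Section \ref{section_hyperbolic} with $m=k$, and fix $\delta\in(0,1)$. Start from $c^0=(s,\dots,s)$ with $s$ large, and for $j\ge1$ define
\[
V_j=\max_i\frac{c_i^{j-1}}{\ell_{t_j}(a_i)},\qquad c_i^j=\max\big\{c_i^{j-1},\,(1-\delta)V_j\,\ell_{t_j}(a_i)\big\}.
\]
Let $J$ be the set of indices $i$ with $c_i^j\ne c_i^{j-1}$. Then $V_j^{-1}(c^{j-1},c^j)$ belongs to the compact set of pairs $c^\pm\in[0,\infty)^m$ such that
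\[
\max_i\frac{c_i^\pm}{\ell_{t_j}(a_i)}=1,\qquad c_i^-=c_i^+\ \ (i\notin J),\qquad c_i^\pm\le(1-\delta)\,\ell_{t_j}(a_i)\ \ (i\in J).
\]
By Lemma \ref{lemma_hyperbolicgates}, $U_J$ is a gate for all these pairs, and there are only finitely many sets $J$. The entries of $c^j$ never decrease. So for any $\e>0$ the forms $\alpha_j=\omega_{c^j}$ make up an $\e$-chain if $s$ is large. Moreover $|\alpha_j|$ is comparable to $V_j$, and for $i\equiv j$ modulo $k$ we have
\[
V_{j+1}\ge\frac{c_i^j}{\ell_{t_{j+1}}(a_i)}\ge(1-\delta)\,\frac{\ell_{t_j}(a_i)}{\ell_{t_{j+1}}(a_i)}\,V_j.
\]
Proposition \ref{prop_shadowing} gives $\lambda(g)\ge\Sigma+k\log(1-\delta)$. Letting $\delta\to0$ and taking the supremum, we obtain $\lambda(g)\ge\Theta(g)$.

\emph{Acceleration.} If $\Theta(g)>0$, some ratio $\ell_t(a_1)/\ell_t(a_2)$ is nonconstant. Use the setting of Section \ref{section_hyperbolic} with $m=2$, and choose $t_1<t_2<t_1+2\pi$ and $c_1,c_2>0$ with
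\[
\frac{\ell_{t_1}(a_1)}{\ell_{t_1}(a_2)}<\frac{c_1}{c_2}<\frac{\ell_{t_2}(a_1)}{\ell_{t_2}(a_2)}.
\]
Then $i$ is the only leading index at time $t_i$. By Lemma \ref{lemma_hyperbolicgates}, Lemma \ref{lemma_twogates} applies with $\eta_1=c_2\omega_2$, $U_1=U_{\{2\}}$, $\eta_2=c_1\omega_1$ and $U_2=U_{\{1\}}$.

\emph{The upper bound in negative curvature.} Let $b(t)$ be the maximum of the integral of $f_t$ over the invariant probability measures of the unit speed geodesic flow of $g_t$. By compactness, $b$ is upper semicontinuous. Each nontrivial class $a$ contains a unique closed $g_t$-geodesic. It depends smoothly on $t$, and the average of $f_t$ over it is $-\partial_t\log\ell_t(a)$. Periodic measures are dense among the invariant ones \cite{Si}, so
\[
b(t)=\sup_a\big(-\partial_t\log\ell_t(a)\big).
\]
Thus $b$ is also lower semicontinuous, and hence continuous. Given $\e>0$, we can cut $\T$ into finitely many intervals on each of which a single $a$ attains this supremum to within $\e$. It follows that $\int_0^{2\pi}b\le\Theta(g)$.

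For each $\e>0$ there is $L$ such that, for all $t$, the average of $f_t$ over every $g_t$-geodesic arc of length $L$ is at most $b(t)+\e$. Otherwise a limit of the measures on longer and longer arcs would contradict the definition and continuity of $b$. Now take a geodesic of $g$ with $v\to\infty$ and cut it into arcs of length $L$. Their durations tend to $0$, they are asymptotically $C^1$-close to frozen geodesic arcs, and $\log v$ is asymptotically constant on each of them. By \eqref{eq_speed},
\[
\limsup_{t\to\infty}\frac{2\pi}{t}\log v(t)\le\int_0^{2\pi}b\le\Theta(g).
\]
A geodesic whose speed does not tend to infinity has $\liminf t^{-1}\log v\le0$. Hence $\lambda(g)\le\Theta(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_main}(i)]
Fix classes $a,b$ that are independent in real homology. Given a fluctuation, or a loop of metrics, we can perturb it independently at $t=0$ and $t=\pi$ using cutoff functions of $t$. By Lemma \ref{lemma_generic}, an arbitrarily small perturbation of this kind makes shortest closed geodesics unique at both times, and makes the values of $L_a/L_b$ at the two times different. By (B1), $L_a$ and $L_b$ are the stable lengths of $a$ and $b$.

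In genus at least $2$ this implies $\Theta>0$. That is an open condition, since stable lengths depend continuously on the metric, and Theorem \ref{theorem_rate} applies. On the torus, the stable norms at $t=0$ and $t=\pi$ are not proportional, and Lemmas \ref{lemma_torusgates} and \ref{lemma_twogates} show that a neighbourhood of the perturbed loop is accelerating. In both cases the interior of the accelerating set is dense.
\end{proof}

\subsection{Small Fluctuations near a Horseshoe}

\begin{proof}[Proof of Theorem \ref{theorem_horseshoe}]
Let $x$ denote the ray of the momentum in $T^*M$, and let $X_t$ be the unit speed geodesic vector field of $g_t$ on the bundle of rays. Put $r=\log v$. By homogeneity and \eqref{eq_speed}, the equations of motion with respect to arclength are
\begin{equation}\label{eq_slowfast}
x'=X_t(x),\qquad t'=e^{-r},\qquad r'=e^{-r}f_t(x).
\end{equation}
Let $w=c(\Delta/\mu)^2$, where $c>0$ is a small constant, and let $r_0=-\log w$. Since $\Delta\le C\mu$, the number $w$ is small. In \eqref{eq_slowfast}, replace $e^{-r}$ by a smooth function $\rho(r)>0$ that equals $e^{-r}$ for $r\ge r_0$ and satisfies $\rho,|\rho'|\le2w$. The orbits that we construct will stay in $\{r\ge r_0\}$. Note that $|dr/dt|\le C$, and therefore $t\to\infty$ along every orbit.

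\emph{Choosing the itinerary.} Take $\gamma_i$, $\Sigma_i\cong B\times B$ and $P_{ij}$ from (C1), and write $z=(t,r)\in\R^2$. If $\U$ and $c$ are small, the modified vector field is uniformly $C^1$-close to the product of the geodesic field of $g^0$ with zero, and its $z$-component has $C^1$ norm $O(w)$. By the implicit function theorem, its transitions from $\Sigma_i\times\R^2$ to $\Sigma_j\times\R^2$ have the form
\[
(\bar x^s,x^u)=\tilde P_{ij}(x^s,\bar x^u,z),\qquad\bar z=z+Z_{ij}(x^s,\bar x^u,z).
\]
In the maximum norm, $\tilde P_{ij}$ is $\frac15$-Lipschitz with values in $B\times B$, while $Z_{ij}$ and its Lipschitz constant are at most $C_0w\le\frac12$. Also $\tilde P_{ij}(\cdot,\cdot,z)$ is $O(w)$-close to the corresponding map $P_{ij}^t$ of the frozen field $X_t$.

By a \emph{disc} we mean the graph of a map $x^u\mapsto(x^s,z)=(\sigma(x^u),\zeta(x^u))$, defined on $B$, where $\sigma$ is $1$-Lipschitz and $\zeta$ is $2C_0w$-Lipschitz. We call $\zeta(0)$ its \emph{reading}. Given a disc in $\Sigma_i\times\R^2$, an index $j$ and $\bar x^u\in B$, the equation
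\[
x^u=\tilde P_{ij}^u\big(\sigma(x^u),\bar x^u,\zeta(x^u)\big)
\]
has a unique solution by contraction, and this solution is $\frac15$-Lipschitz in $\bar x^u$. As functions of $\bar x^u$, the quantities $\bar x^s$ and $\bar z$ then have Lipschitz constants at most $\frac15$ and $\frac25C_0w+C_0w$. So the image of the disc contains a disc in $\Sigma_j\times\R^2$.

Start from the disc $\sigma=0$, $\zeta=(0,\log v_0)$. We may choose each new index after seeing the reading of the current disc. The preimages of the successive discs are nested nonempty compact sets, so some orbit passes through all of them. At each step, its $z$-coordinate is within $O(w)$ of the reading.

\emph{The change in speed.} Let $m_i(t)=-\frac{d}{dt}\log L_i(t)$, which is the average of $f_t$ over the continuation of $\gamma_i$. Both $f$ and $m_i$ have $C^1$ norm $O(\mu)$. Since $\int_0^{2\pi}m_i=0$, we have
\[
\int_0^{2\pi}\max(m_1,m_2)=\frac\Delta2,\qquad\int_0^{2\pi}\min(m_1,m_2)=-\frac\Delta2.
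\]
Use the indices in constant blocks of $Q=\lceil w^{-1/2}\rceil$ steps. For an \emph{ascending} block, choose the index $i$ that maximises $m_i$ at the time $t$ read at the start of the block. For a \emph{descending} block, choose the one that minimises it.

During a block, $z$ changes by $O(w^{1/2})$. So successive intersections with $\Sigma_i$ satisfy the relation defined by the contraction $P_{ii}^t$, up to errors $O(w^{1/2})$. The $l$th intersection is therefore within distance $C(5^{-l}+5^{-(Q-l)}+w^{1/2})$ of the fixed point of $P_{ii}^t$, which lies on the continuation of $\gamma_i$. As long as $r\ge r_0$, it follows that the time average of $f$ over the block is $m_i(t)+O(\mu w^{1/2})$.

By \eqref{eq_speed}, a full period covered by ascending blocks changes $r$ by $\Delta/2+O(\mu w^{1/2})$, which is at least $\Delta/4$ if $c$ is small. In the same way, a full period covered by descending blocks lowers $r$ by at least $\Delta/4$. Since $|dr/dt|\le C$, during a run of ascending blocks $r$ never falls more than a constant $C_1$ below its starting value.

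Let $\log v_0\ge r_0+C_1+2$, which is a condition of the form $v_0\ge C(\mu/\Delta)^2$. Using only ascending blocks gives an exponentially diffusive geodesic. For an oscillatory one, ascend until the reading of $r$ exceeds $\log v_0+l$, then descend until it falls below $\log v_0$, and repeat for $l=1,2,\dots$. In both cases $r\ge r_0$ throughout, so the orbit solves \eqref{eq_slowfast}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_main}(ii)]
By (C2), the hypothesis of Theorem \ref{theorem_horseshoe} holds on an open and dense subset of $\S$. Let $\U$ be the union of the neighbourhoods given by that theorem, pulled back to $\F$ in the case of embeddings. In each of them the condition $\Delta>0$ is open. It is also dense. Indeed, if $L_1/L_2$ is constant, perturb near $t=0$ only, in the direction given by Lemma \ref{lemma_separation} for the continuations of $\gamma_1$ and $\gamma_2$. This changes $L_1/L_2$ at $t=0$ but not at $t=\pi$.
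\end{proof}

\appendix

\section{Known Results Used in the Proofs}

\subsection*{Hyperbolic groups}
Let $\Gamma=\pi_1(M)$ be non-elementary and word-hyperbolic, so that $X$ is a Gromov hyperbolic space. The following facts are standard \cite{BH,CDP}.
\begin{enumerate}[({A}1)]
\item (Morse lemma.) Two quasi-geodesics in $X$ with the same endpoints are at Hausdorff distance bounded in terms of $X$ and their quasi-geodesic constants.
\item Let $\pi$ be a nearest-point projection to a closed quasi-convex subset of $X$. Then $\pi$ is coarsely Lipschitz. If $\pi x$ and $\pi x'$ are sufficiently far apart, then $[x,\pi x]\cup[\pi x,\pi x']\cup[\pi x',x']$ is a quasi-geodesic. All constants depend only on $X$ and on the quasi-convexity constant.
\item (Ping-pong.) Elements of infinite order have positive stable length. Any finite list of them can be conjugated, one at a time, so that their pairs of fixed points on $\partial\Gamma$ are disjoint. Sufficiently high powers of the conjugates then freely generate a subgroup whose orbit map to $X$ is a quasi-isometric embedding.
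\end{enumerate}

\subsection*{Minimal geodesics on surfaces}
A geodesic is \emph{minimal} if its lift to $X$ minimises length between any two of its points.
\begin{enumerate}[(B1)]
\item On a closed orientable surface of positive genus, a shortest closed geodesic in a nontrivial free homotopy class is minimal, so its length is the stable length of the class. On the torus this length is the stable norm of the class, and the geodesic is simple if the class is primitive \cite{Mo,He,Ba88}.
\item The stable norm of a Riemannian $2$-torus is strictly convex, and it is differentiable in every irrational direction. It is differentiable at a primitive class $h$ if and only if the shortest closed geodesics in $h$ foliate the torus \cite{Ba88,Ba94}.
\item A minimal geodesic on a $2$-torus has an asymptotic direction. Suppose this is the direction of a primitive class $h$. Then either the geodesic is a shortest closed geodesic in $h$, or its lift is backward and forward asymptotic to two distinct adjacent lifts of such geodesics \cite{Ba88}.
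\end{enumerate}

\subsection*{Horseshoes}
Let $B$ be the closed unit ball in $\R^{\dim M-1}$, and give products the maximum norm.
\begin{enumerate}[(C1)]
\item Suppose a geodesic flow has a hyperbolic periodic orbit with a transverse homoclinic. Then there are hyperbolic closed geodesics $\gamma_1,\gamma_2$ with different images, joined in both directions by transverse heteroclinics. There are transversals $\Sigma_i$ to $\gamma_i$, with coordinates $(x^s,x^u)\in B\times B$, and for all $i,j\in\{1,2\}$ there is a transition along the flow, with bounded flight time, from a subset of $\Sigma_i$ to $\Sigma_j$. This transition sends $(x^s,x^u)$ to $(\bar x^s,\bar x^u)$ exactly when $(\bar x^s,x^u)=P_{ij}(x^s,\bar x^u)$, where $P_{ij}:B\times B\to\operatorname{int}(B\times B)$ is smooth and $\|DP_{ij}\|<\frac1{10}$. The fixed point of $P_{ii}$ lies on $\gamma_i$. This is Shilnikov's cross form \cite{Sh}, obtained by including many turns round $\gamma_i$ and $\gamma_j$ in each transition; see also \cite{GT}.
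\item The embedded spheres in $\R^3$ that have a hyperbolic closed geodesic with a transverse homoclinic form a $C^\infty$-open and dense set, and the same is true of metrics on the sphere. Openness is clear. For density, approximate by an analytic surface and use \cite[Theorems 1, 3 and 5]{Cl22}. These state that a generic analytic surface is Kupka--Smale (no Floquet multiplier is a root of unity, and all homoclinics and heteroclinics are transverse), and that it has a transverse homoclinic if it has a nonhyperbolic closed geodesic. The corresponding statements for metrics are in \cite{CP,Co}. In the remaining case there is a hyperbolic closed geodesic, and by \cite[Theorem A]{CO} every hyperbolic closed geodesic of a Kupka--Smale closed surface has a homoclinic.
\end{enumerate}

\end{document}
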